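\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lm}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Realization of smooth quaternionic-contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth integrable quaternionic-contact manifold of
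dimension at least 7 is the conformal infinity of a
quaternionic-K\"ahler metric, and the convex boundary of a unique germ of
quaternionic manifold. It can be embedded as a two-sided hypersurface if
and only if it is real analytic, and the embedding is then unique. We
also construct examples that are not analytic.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Kuranishi and Akahori (\cite{Kur82}, \cite{Aka87}),
smoothness is enough to realize locally a strictly pseudoconvex CR
manifold of dimension at least 7 as a hypersurface of a complex manifold.
We answer here the corresponding question for the structures that appear
at infinity of quaternionic-K\"ahler manifolds. Throughout, $n\geq1$,
and all objects are $C^\infty$, up to the boundary if there is one.

\begin{defi}[\cite{Biq00}, \cite{Duc04}]
A distribution $H$ of codimension 3 on $M^{4n+3}$ is quaternionic contact
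(QC) if it carries a metric $g_H$ and, locally, a quaternionic triple
$(I_1,I_2,I_3)$ and defining 1-forms $\eta_i$ with
$d\eta_i|_H=g_H(I_i\cdot,\cdot)$. It is integrable if there are Reeb
vector fields $R_i$, that is, $\eta_i(R_j)=\delta_{ij}$ and
$(\iota_{R_i}d\eta_j+\iota_{R_j}d\eta_i)|_H=0$. Integrability is
automatic for $n\geq2$.
\end{defi}

\begin{defi}[\cite{Duc06}]
A hypersurface $M$ of a quaternionic manifold $(N,\cQ)$, possibly its
boundary, is a QC-hypersurface if the maximal $\cQ$-invariant subbundle
$H\subset TM$ is QC with quaternionic structure $\cQ|_H$.
\end{defi}

In this case the Hessian of a defining function $\rho$ is definite on $H$.
If the sign of $\rho$ is chosen to make it negative, we call $\{\rho>0\}$
the \emph{convex side} of $M$. A QC boundary is called convex if $N$ lies
on this side, as for the unit ball of $\HH^{n+1}$, and concave otherwise.

Biquard \cite{Biq00} for $n\geq2$, and Duchemin \cite{Duc04} for $n=1$,
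showed that a real analytic integrable QC-distribution is the conformal
infinity of an asymptotically hyperbolic quaternionic-K\"ahler (AHQK)
metric defined near $M$. Duchemin \cite[Theorem 1.1]{Duc06} then
realized $M$ as a QC-hypersurface separating this metric from one of
signature $(4,4n)$. His statement does not mention analyticity, but his
proof uses it to complexify the twistor space
\cite[Proposition 4.1]{Duc06}. Without analyticity, the only existence
theorem known to us is that of Biquard \cite{Biq02}, which produces
complete metrics for small deformations of the standard sphere.

Our main result needs no analyticity, compactness or closeness to the
model. The tensor $a^\xi$ in it is defined in \eqref{eq:a}.

\begin{thm}\label{thm:main}
Let $(M^{4n+3},H)$ be a smooth integrable QC-manifold, $n\geq1$. There is
a quaternionic manifold with boundary $(N^{4n+4},\cQ)$, with a defining
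function $\rho\geq0$ of $\partial N$, such that:
\begin{itemize}
\item[(i)] $\partial N=M$ is a convex QC boundary with distribution $H$.
\item[(ii)] The interior of $N$ has a positive definite
quaternionic-K\"ahler metric, compatible with $\cQ$, of the form
\begin{equation}\label{eq:g}
g=\frac1{\rho^2}\Big(d\rho^2+\sum_{i=1}^3(d\rho\circ I_i)^2\Big)+\frac h\rho\,,
\end{equation}
where $h$ is smooth up to $M$ and $h|_H$ is a compatible metric of $H$.
Thus $g$ is AHQK with conformal infinity $H$.
\item[(iii)] If $\nabla^g$ is the Levi-Civita connection, then
$\nabla^g-a^{-d\rho/\rho}$ extends to a smooth quaternionic connection
on $N$.
\item[(iv)] If $N'$ is any quaternionic manifold satisfying (i), the
identity of $M$ extends to a unique germ of quaternionic isomorphism from
$N$ to $N'$.
\end{itemize}
\end{thm}

The other side of $M$ behaves differently. We say that $H$ is analytic if
it is real analytic for some analytic atlas compatible with the smooth
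structure of $M$.

\begin{thm}\label{thm:two}
For a smooth integrable QC-manifold $(M^{4n+3},H)$, $n\geq1$, the
following are equivalent:
\begin{itemize}
\item[(a)] $H$ is analytic.
\item[(b)] $M$ is a QC-hypersurface in a quaternionic manifold without
boundary.
\item[(c)] $M$ is the concave QC boundary of a quaternionic manifold.
\end{itemize}
The germ along $M$ of the manifold in (b) is unique. Near $M$, the
complement of $M$ in it has a compatible quaternionic-K\"ahler metric of
the form \eqref{eq:g}, definite on the convex side and of signature
$(4,4n)$ on the other.
\end{thm}

\begin{thm}\label{thm:ex}
For every $n\geq1$, there is a smooth integrable QC-distribution on a
ball of $\mathbb{R}^{4n+3}$ that is not analytic.
\end{thm}

So the theorem of \cite{Duc06} does require analyticity, and Theorem
\ref{thm:main} gives exactly the half of it that holds in the smooth case.

Duchemin asks in \cite[Section 5]{Duc06} whether all QC-hypersurfaces
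come from his construction. Theorem \ref{thm:two} says that they do. In
particular, by \cite[Theorem 5.1]{Duc06}, the second fundamental forms
that he defines always vanish. Earlier rigidity results are due to Ivanov,
Minchev and Vassilev \cite{IMV17}, for hypersurfaces of hyper-K\"ahler
manifolds and of $\HH P^{n+1}$. In the opposite direction, Gover, Neusser
and Willse \cite{GNW22} obtain QC-hypersurfaces from holonomy reductions.
The equivalence of (a) and (b) is an analogue of a theorem of LeBrun on
conformal 3-manifolds \cite{LeB84}.

As in \cite{Biq02}, we first fill the twistor CR manifold of $M$ by a
complex manifold, and then extend its real structure and contact form. The
first step is a theorem of Catlin \cite{Cat94}. The difficulty in the
second is that the CR manifold is in general not locally embeddable, so
that Lewy's extension theorem is not available. We replace it by a
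subelliptic heat flow.

Section 2 proves an identity for the Hessian of a QC-hypersurface, which
is the source of the rigidity. Section 3 develops the twistor
correspondence up to the boundary, and Section 4 contains the extension
theorem for CR maps. The three theorems are proved in Section 5.

\section{Hypersurfaces in quaternionic manifolds}

In this section $(N^{4n+4},\cQ)$ is a quaternionic manifold, possibly
with boundary, and $\nabla$ is a quaternionic connection, that is, a
torsion-free connection preserving $\cQ$.

\subsection{Quaternionic connections}
We take the following facts from \cite{Sal86} and \cite{AM96}. The other
quaternionic connections are $\nabla+a^\xi$, where $\xi$ is a 1-form and
\begin{equation}\label{eq:a}
2a^\xi_XY=\xi(X)Y+\xi(Y)X-\sum_i\big(\xi(I_iX)I_iY+\xi(I_iY)I_iX\big).
\end{equation}
This is half the tensor of \cite[Lemma 2.1]{Duc06}; with our
normalization, (iii) of Theorem \ref{thm:main} holds on the hyperbolic
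ball. The curvature has the form
$$R^\nabla(X,Y)=W(X,Y)+a_X^{P(Y)}-a_Y^{P(X)},$$
where $P$ is a 1-form with values in $T^*N$. The Weyl tensor $W$ does not
depend on $\nabla$, is of type $(1,1)$ for each complex structure
$I\in\cQ$, and vanishes if and only if $N$ is locally $\HH P^{n+1}$.
For $Y,Z\in T^{0,1}_I$, formula \eqref{eq:a} reduces to
$a^\xi_YZ=\xi(Y)Z+\xi(Z)Y$. Hence
\begin{equation}\label{eq:curv}
R^\nabla(X,Y)Z\in\operatorname{span}(X,Y,Z)\quad\text{for }X,Y,Z\in T^{0,1}_I .
\end{equation}

Let $(i,j,k)$ denote a cyclic permutation of $(1,2,3)$. On the
$SO(3)$-bundle of quaternionic frames, define the connection and
curvature forms by
$$\nabla I_i=\alpha_k\otimes I_j-\alpha_j\otimes I_k,\qquad
F_i=d\alpha_i+\alpha_j\wedge\alpha_k .$$
For a 1-form $\lambda$ on $N$ we put $\lambda_i=\lambda\circ I_i$, and for
any triple of forms we put $\beta_+=\beta_2+\ii\beta_3$. Replacing
$\nabla$ by $\nabla+a^\xi$ changes $\alpha_i$ into $\alpha_i-\xi_i$.
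We have
\begin{equation}\label{eq:dlambda}
\begin{gathered}
d\lambda_i=B_i+\alpha_k\wedge\lambda_j-\alpha_j\wedge\lambda_k,\\
B_i(X,Y)=(\nabla_X\lambda)(I_iY)-(\nabla_Y\lambda)(I_iX).
\end{gathered}
\end{equation}
For a function $\rho$ on $N$, the form $\theta=\rho\alpha_++\lambda_+$
therefore satisfies
\begin{equation}\label{eq:dtheta}
d\theta+\ii\alpha_1\wedge\theta=(d\rho-\ii\lambda_1)\wedge\alpha_++\rho F_++B_+ .
\end{equation}

The twistor space $\pi:\cZ\to N$ is the sphere bundle of complex structures
in $\cQ$. We regard forms on the frame bundle as forms on $\cZ$ by means
of local sections of $(I_1,I_2,I_3)\mapsto I_1$. The $(1,0)$-forms of
$\cZ$ at $I_1$ are spanned by $\alpha_+$ and the $(1,0)$-forms of $I_1$;
the latter include $\lambda_+$. This almost complex structure is
integrable and independent of $\nabla$. The involution $\sigma(I)=-I$ is
antiholomorphic, and the fibres $C_x$ have normal bundle $\cO(1)^{2n+2}$.

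\subsection{The Hessian of a defining function}
Let $M=\{\rho=0\}$ be a QC-hypersurface, with $\rho>0$ on the convex side.
Put $A=\nabla d\rho$ and $\eta_i=d\rho\circ I_i$. By
\cite[Proposition 2.1 and Theorem 3.2]{Duc06}, whose proofs apply also to
a boundary, $A|_H$ is $\cQ$-invariant and definite, and $H$ is integrable.
By \eqref{eq:dlambda}, $d\eta_i|_H=g_H(I_i\cdot,\cdot)$ with
$g_H=-2A|_H$. For a complex structure $I\in\cQ_x$, $x\in M$, let
$$\cV_I=T^{0,1}_I\cap\ker d\rho\subset T_xM\otimes\C .$$

\begin{lm}\label{lm:hess}
The form $A$ vanishes on $\cV_I\times\cV_I$.
\end{lm}

\begin{proof}
Take a local frame with $I_1=I$ and $\nabla I_i=0$ at $x$. Write
$\cV=\cV_{I_1}$ and $\cE=H^{0,1}_{I_1}=\cV\cap\ker\eta_2$, and choose a
section $R$ of $\cV$ with $\eta_2(R)=1$, so that $\cV=\cE\oplus\C R$.
Since $A|_H$ is $\cQ$-invariant and definite, $A(\cE,\cE)=0$, and
$b(X,Y)=A(X,I_2Y)$ is a symplectic form on $\cE$. By the Ricci identity
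and \eqref{eq:curv},
\begin{equation}\label{eq:codazzi}
(\nabla_XA)(Y,Z)=(\nabla_YA)(X,Z)\quad\text{for }X,Y,Z\in\cV .
\end{equation}

Let $X\in\cE_x$ and let $Y$ be a section of $\cE$ along $M$. The vector
$\nabla_XY$ is of type $(0,1)$. Differentiating $d\rho(Y)=0$ and
$\eta_2(Y)=0$ gives $d\rho(\nabla_XY)=0$ and $\eta_2(\nabla_XY)=-b(X,Y)$.
Thus $\nabla_XY\equiv-b(X,Y)R$ modulo $\cE$. Put $\beta=A(R,\cdot)|_\cE$.
Differentiating $A(Y,Z)=0$ for sections $Y,Z$ of $\cE$, we get
$$(\nabla_XA)(Y,Z)=b(X,Y)\beta(Z)+b(X,Z)\beta(Y).$$
With $Z=Y$, equation \eqref{eq:codazzi} becomes $3b(X,Y)\beta(Y)=0$.
So $\beta=0$. As $x$ and $I$ were arbitrary, $A(\cE,\cV)=0$ along $M$.

It follows that $d\rho(\nabla_XR)=-A(X,R)=0$, so $\nabla_XR\in\cV$.
Differentiating $A(Y,R)=0$ now gives
$(\nabla_XA)(Y,R)=b(X,Y)A(R,R)$. The left side is symmetric in $X,Y$
and $b$ is skew and nonzero. Hence $A(R,R)=0$.
\end{proof}

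\section{Twistor spaces}

We now set up the twistor correspondence in a form that is valid at a
boundary. By a \emph{complex manifold with boundary} we mean a manifold
with boundary $\cX$ with an almost complex structure $J$ whose Nijenhuis
tensor vanishes. No holomorphic coordinates are assumed to exist at the
boundary. If $S$ is tangent to $\partial\cX$ and $JS$ points inward, the
Levi form $c$ on $T^{1,0}\partial\cX$ is defined by
$$[L,\bar L']\equiv-2\ii c(L,L')\,S
\mod T^{1,0}\partial\cX\oplus T^{0,1}\partial\cX .$$
It is positive for the unit ball. We call $\cX$ a \emph{filling} of
$\partial\cX$ if $\dim_\C\cX=2n+3$ and $c$ has signature $(2n+1,1)$.

\subsection{The twistor space of a QC-distribution}
We recall the construction of \cite{Biq00} and \cite{Duc04}. Let $H$ be
integrable and fix $g_H$. Let $\omega_i$ be $g_H(I_i\cdot,\cdot)$,
extended by zero on the Reeb fields. The Reeb condition means that the
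$SO(3)$-bundle of triples $(\eta_1,\eta_2,\eta_3)$ has a connection with
$$d\eta_i=\omega_i+\alpha_k\wedge\eta_j-\alpha_j\wedge\eta_k ;$$
the terms in $\eta_j\wedge\eta_k$ are absorbed in the choice of the
$\alpha_i$. Let $\cT\to M$ be the bundle of complex structures $I_1$.
The form $\eta_+$ spans a line bundle $\Theta\subset T^*\cT\otimes\C$,
which does not depend on $g_H$, and
$$d\eta_+\equiv\omega_++\ii\alpha_+\wedge\eta_1\mod\eta_+ .$$
Therefore the characteristic distribution
\begin{equation}\label{eq:char}
T^{0,1}\cT=\{v:\ \eta_+(v)=0,\ \iota_vd\eta_+\in\Theta\}
\end{equation}
has constant rank $2n+2$, and so is involutive. It is spanned by the
$(0,1)$-vector of the fibre and the horizontal lifts of $H^{0,1}_{I_1}$
and of $R_2+\ii R_3$. This is the twistor CR structure. Its real contact
form is $\eta_1$, and
$d\eta_1=\omega_1+\operatorname{Im}(\alpha_+\wedge\bar\eta_+)$ shows that
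$d\eta_1(\cdot,J\cdot)$ has Hermitian signature $(2n+1,1)$. The involution
$\sigma(I)=-I$ satisfies $\sigma^*\Theta=\overline\Theta$, so it is anti-CR.

\begin{lm}\label{lm:normal}
In any filling of $\cT$, the fibres $C_x$ of $\cT$ have normal bundle
$\cO(1)^{2n+2}$.
\end{lm}

\begin{proof}
Along $\cT$, the holomorphic tangent bundle of the filling is
$(T\cT\otimes\C)/T^{0,1}\cT$, with $\bar\partial$ given by the Lie
bracket. Vector fields that project to $M$ thus give holomorphic normal
sections. So the normal bundle is the quotient of the trivial bundle
$T_xM\otimes\C$ by $H^{0,1}_{I_1}\oplus\C(R_2+\ii R_3)$. This quotient is
$$\big(\C^{2n}\otimes\C^2/\cO(-1)\big)\oplus\big(S^2\C^2/\cO(-2)\big)
=\cO(1)^{2n}\oplus\cO(1)^2 .\qedhere$$
\end{proof}

\subsection{The twistor space of a QC-hypersurface}

\begin{prop}\label{prop:CR}
If $M$ is a QC-hypersurface of $N$, the map $I\mapsto I|_H$ is a CR
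isomorphism from $\cZ|_M$ onto $\cT$. The Levi form has signature
$(2n+1,1)$ from the convex side.
\end{prop}

\begin{proof}
The bundle $T^{0,1}(\cZ|_M)$ consists of the vectors $v$ with
$\alpha_+(v)=0$ and $X=\pi_*v\in\cV_{I_1}$. For such a vector,
$\eta_1(v)=\eta_+(v)=0$. The endomorphism $I_+=I_2+\ii I_3$ vanishes on
$T^{0,1}_{I_1}$ and takes its values there. By \eqref{eq:dlambda} with
$\lambda=d\rho$,
$$\iota_vd\eta_+\equiv A(X,I_+\,\cdot\,)\mod\eta_+ .$$
If $\eta_+(Y)=0$, then $I_+Y\in\cV_{I_1}$, so $A(X,I_+Y)=0$ by Lemma
\ref{lm:hess}. Thus $v$ belongs to \eqref{eq:char}, and the two CR
structures agree because they have the same rank. Finally
$\eta_1=d\rho\circ J$ on $\cZ$, so the Levi form of $\{\rho\geq0\}$ is a
positive multiple of $d\eta_1(\cdot,J\cdot)$.
\end{proof}

\subsection{Real curves}

\begin{lm}\label{lm:curves}
Let $\widetilde\cX^{4n+6}$ be an almost complex manifold without boundary,
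with a free antiholomorphic involution $\sigma$. Let $C$ be an embedded
$\sigma$-invariant holomorphic sphere along which the Nijenhuis tensor
vanishes, with normal bundle $\nu=\cO(1)^{2n+2}$.

Then the $\sigma$-invariant holomorphic spheres close to $C$ are the
fibres of a smooth fibration $\pi$ of a neighbourhood of $C$ over a
manifold $\widetilde N^{4n+4}$. If $N\subset\widetilde N$ is a smooth
domain, open or closed, and $J$ is integrable on $\pi^{-1}(N)$, then $N$
is a quaternionic manifold with twistor space $\pi^{-1}(N)$.
\end{lm}

\begin{proof}
Write the nearby spheres as graphs over $C$. The linearization of the
equation for holomorphic curves is the operator $\bar\partial$ of $\nu$.
It is onto, hence also onto between $\sigma$-invariant sections. By the
implicit function theorem and elliptic regularity
(see \cite[Chapter 3]{MS12}), the invariant solutions form a smooth family
with tangent space $H^0(\nu)^\sigma$, of real dimension $4n+4$. An invariant
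section that vanishes at $z$ also vanishes at $\sigma(z)$, so it is zero.
The evaluation map of the family is therefore a local diffeomorphism along
$C$. It is injective on $C$, hence a diffeomorphism after shrinking the
family.

After shrinking again, the curves $C_x$ with $x\in N$ have normal bundle
$\cO(1)^{2n+2}$. Evaluation at $z\in C_x$ gives a complex structure $I_z$
on $T_xN=H^0(\nu)^\sigma$. The $I_z$ form the sphere of a quaternionic
structure $\cQ_x$, which is smooth in $x$. Over the interior of $N$, the
inverse twistor theorem \cite{PP89} states that $\cQ$ has no intrinsic
torsion and that $z\mapsto I_z$ is a biholomorphism onto its twistor
space. Both properties pass to the boundary by continuity.
\end{proof}

\subsection{Contact forms and metrics}
Let $\Theta\subset\Lambda^{1,0}\cZ$ be a line subbundle on the twistor
space of a quaternionic manifold $N$. We call it \emph{admissible} if it
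is holomorphic, satisfies $\sigma^*\Theta=\overline\Theta$, and has degree
$-2$ on the fibres. Here holomorphic means that $\iota_vd\theta\in\Theta$
for sections $\theta$ of $\Theta$ and $v\in T^{0,1}\cZ$. The next two
statements are a version with boundary of LeBrun's inverse construction
\cite{LeB89}; compare \cite[III.2]{Biq00} in the analytic case.

\begin{lm}\label{lm:form}
Locally on $N$, an admissible $\Theta$ is spanned by
$\theta=\rho\alpha_++\lambda_+$, where the function $\rho$ and the 1-form
$\lambda$ are real, and unique up to a common factor. At a zero of $\rho$
one has $d\rho=\lambda\neq0$.
\end{lm}

\begin{proof}
The forms $\rho\alpha_++\lambda_+$ take values in the vertical tangent
bundle, which is $\cO(2)$ on $C_x$. By \eqref{eq:dtheta}, they are
holomorphic along $C_x$. This gives an injection
$$\C\oplus(T_x^*N\otimes\C)\longrightarrow
H^0\big(C_x,\Lambda^{1,0}\cZ\otimes\cO(2)\big).$$
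The bundle on the right is an extension of $\cO$ by $\cO(1)^{2n+2}$, so
both sides have dimension $4n+5$. Hence $\Theta|_{C_x}\simeq\cO(-2)$
corresponds to a line of pairs $(\rho,\lambda)$. This line is the kernel
of a smooth family of linear maps of constant rank, so it is smooth in
$x$. It is real, because $\sigma$ lifts to
$(I_1,I_2,I_3)\mapsto(-I_1,I_2,-I_3)$, which conjugates $\alpha_+$ and,
for real $\lambda$, also $\lambda_+$.

Suppose that $\rho(x)=0$. Then $\lambda\neq0$ at $x$, and $\theta$ vanishes
on vertical vectors. Evaluate \eqref{eq:dtheta} on the horizontal lift of
$X\in T^{0,1}_{I_1}$ and on a vertical vector. Since $\Theta$ is
holomorphic, we get $0=(d\rho-\ii\lambda_1)(X)=(d\rho-\lambda)(X)$.
The form $d\rho-\lambda$ is real, so it vanishes at $x$.
\end{proof}

\begin{prop}\label{prop:metric}
Let $M$ be the boundary of $N$ or a cooriented hypersurface in $N$, and let
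$H$ be the maximal $\cQ$-invariant subbundle of $TM$. Suppose that an
admissible $\Theta$ annihilates the tangent spaces of the fibres over $M$.
Then near $M$ there are a defining function $\rho$, a quaternionic
connection $\nabla$ and a smooth $\cQ$-invariant symmetric tensor $h$ such
that:
\begin{itemize}
\item[(i)] the forms $\eta_i=d\rho\circ I_i$ satisfy
$d\eta_i|_H=h(I_i\cdot,\cdot)|_H$;
\item[(ii)] the tensor $g$ of \eqref{eq:g} is parallel for
$\nabla'=\nabla+a^{-d\rho/\rho}$.
\end{itemize}
If $h|_H$ is positive, then near $M$ the tensor $g$ is a
quaternionic-K\"ahler metric with Levi-Civita connection $\nabla'$. It is
definite for $\rho>0$ and has signature $(4,4n)$ for $\rho<0$.
\end{prop}

\begin{proof}
In Lemma \ref{lm:form}, $\rho$ vanishes on $M$, so it is a defining
function. The coorientation orients the line of pairs $(\rho,\lambda)$,
and we can choose a generator on a whole neighbourhood of $M$. We have
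$d\rho-\lambda=\rho\xi$ with $\xi$ smooth. Passing to $\nabla+a^\xi$
replaces $\lambda$ by $\lambda+\rho\xi$, so we may assume
$\lambda=d\rho$.

The connection forms of $\nabla'$ are $\alpha_i'=\alpha_i+\eta_i/\rho$, and
$\theta=\rho\alpha_+'$. By \eqref{eq:dlambda}, its curvature forms are
\begin{equation}\label{eq:F}
F_i'=\frac{\eta_j\wedge\eta_k-d\rho\wedge\eta_i}{\rho^2}+\frac{B_i}{\rho}+F_i .
\end{equation}
Since $d\alpha'_+\equiv F'_+$ modulo $\alpha'_+$ and $\Theta$ is
holomorphic, $F'_+$ is of type $(2,0)$ for $I_1$, in every frame. Thus
$F_3'(I_1X,Y)=F_2'(X,Y)$, and cyclically. It follows that
$g(X,Y)=-F_i'(I_iX,Y)$ does not depend on $i$, and
$F_i'=g(I_i\cdot,\cdot)$. The $F_i'$ are skew, so $g(X,Y)=g(I_iY,I_iX)$
for each $i$. Applying this with $i=1,2,3$ in turn shows that $g$ is
symmetric, and then that it is $\cQ$-invariant.

The first numerator in \eqref{eq:F} is $g_0(I_i\cdot,\cdot)$, where
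$g_0=d\rho^2+\sum\eta_i^2$. So $g$ has the form \eqref{eq:g}, with
$h(I_i\cdot,\cdot)=B_i+\rho F_i$ smooth. This gives (i), by
\eqref{eq:dlambda}.

The tensor $\nabla'_Xg$ is symmetric and $\cQ$-invariant. By the Bianchi
identity, the cyclic sum of $(\nabla'_Xg)(I_1Y,Z)$ is zero. Taking
$X,Y\in T^{1,0}_{I_1}$ and $Z\in T^{0,1}_{I_1}$, we find
$(\nabla'_Xg)(Y,Z)=(\nabla'_Yg)(X,Z)$. Hence the trilinear form
$(\nabla'_Xg)(Y,I_2Y')$ on $T^{1,0}_{I_1}$ is symmetric in $X,Y$. It is
also skew in $Y,Y'$, so it vanishes. As $\nabla'_Xg$ has type $(1,1)$,
we get $\nabla'_Xg=0$ for $X\in T^{1,0}_{I_1}$, and (ii) follows by
conjugation.

Along $M$, the form $g_0$ is semi-positive of rank 4 with kernel $H$. If
$h|_H>0$, the signature of $g$ for small $\rho\neq0$ is therefore as
stated. The connection $\nabla'$ is torsion-free and preserves $g$ and
$\cQ$, which proves the last assertion.
\end{proof}

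\section{Extension of CR maps}

This section contains the analysis. The idea comes from the Heisenberg
group. There, the formula of \cite{FS74} for $\Box_b$ expresses the
central derivative of a CR function by its sub-Laplacian, so that the
holomorphic extension solves a heat equation. We solve such an equation
first, and check the Cauchy--Riemann equations afterwards.

\begin{thm}\label{thm:ext}
Let $\cX$ be a filling, $n\geq1$, let $\cY$ be a complex manifold with
boundary, and let $f:\partial\cX\to\partial\cY$ be a CR map. Suppose that
$J\,df(S)$ points strictly into $\cY$ whenever $S\in T\partial\cX$ and $JS$
points strictly into $\cX$. Then $f$ extends to a holomorphic map from a
neighbourhood of $\partial\cX$ to $\cY$, smooth up to the boundary. The germ
of the extension at each boundary point is unique.
\end{thm}

\begin{proof}
Unique germs along a closed subset of a manifold patch together on a
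neighbourhood of it. So we work near one point $x_0\in\partial\cX$.

\smallskip\noindent\emph{Step 1: the equation.}
Take coordinates $(x,t)$ with $\cX=\{t\geq0\}$ and $x$ in a small ball $B$
around $x_0$. Let $\chi\in C_c^\infty(B)$ be nonnegative and equal to 1 near
$x_0$, and put $\iota(x,\tau)=(x,\tau\chi(x)^2)$. For small $\tau\geq0$, the
hypersurface $\iota(B\times\{\tau\})$ has Levi signature $(2n+1,1)$. We
choose on $B$, smoothly in $\tau$, real vector fields $V,S$ with
$\partial_t=\iota_*V+J\iota_*S$. We choose also a frame
$\bar L_j=X_j+\ii Y_j$, $1\leq j\leq2n+2$, of the $(0,1)$-vectors of this
hypersurface such that
\begin{equation}\label{eq:levi}
[L_j,\bar L_k]\equiv-2\ii\varepsilon_j\delta_{jk}S\mod D,\qquad
\varepsilon_j=\pm1,\quad\sum_j\varepsilon_j=2n .
\end{equation}
Here $D$ stands for the collection of the fields $X_j,Y_j$. With
$\Delta=\sum(X_j^2+Y_j^2)$, we get
\begin{equation}\label{eq:box}
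\sum_jL_j\bar L_j\equiv\Delta-2n\ii S\mod D .
\end{equation}
Put $\bar L_0=\partial_\tau-\chi^2V-\ii\chi^2S$. Where $\chi>0$, the map
$\iota$ is a local diffeomorphism, and it sends
$\bar L_0,\dots,\bar L_{2n+2}$ to a frame of $T^{0,1}\cX$. For $j,k\geq1$,
the brackets $[\bar L_0,\bar L_k]$ and $[\bar L_j,\bar L_k]$ are killed by
$d\tau$. So, where $\chi>0$, they are combinations of
$\bar L_1,\dots,\bar L_{2n+2}$ with bounded coefficients. For
$[\bar L_j,\bar L_k]$ the coefficients are smooth on all of $B$.

Identify $\cY$ near $f(x_0)$ with a half-space of $\mathbb{R}^{2m}$. Let
$\vartheta$ be a $\C^m$-valued coframe of $(1,0)$-forms, extended to a
coframe of $\mathbb{R}^{2m}$. At points of $\cY$, integrability gives
$d\vartheta=\gamma\wedge\vartheta$ for a smooth matrix of 1-forms $\gamma$.
For a map $u(x,\tau)$ into $\mathbb{R}^{2m}$, set $\Phi=u^*\vartheta$ and
$w_j=\Phi(\bar L_j)$, $j\geq1$. We consider the problem
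\begin{equation}\label{eq:flow}
\Phi(\bar L_0)=\frac{\chi^2}{2n}\sum_{j\geq1}L_jw_j,\qquad u(\cdot,0)=f .
\end{equation}
If $F$ is a holomorphic extension of $f$ and the support of $\chi$ is small,
then $F\circ\iota$ is a solution.

By \eqref{eq:box}, both sides of \eqref{eq:flow} contain the term
$-\ii\chi^2\vartheta(Su)$, which cancels. Since
$\vartheta:\mathbb{R}^{2m}\to\C^m$ is a real isomorphism, the equation becomes
\begin{equation}\label{eq:heat}
\partial_\tau u=\chi^2\Big(\frac1{2n}\Delta u+Vu+G_0(x,\tau,u,Du)\Big),
\end{equation}
where $G_0$ is a polynomial in $Du$ of degree at most 2, without constant
term. Let $Z=(Z_a)$ be the collection of real fields $\chi D/\sqrt{2n}$.
The right side of \eqref{eq:heat} can be written
$$\mathcal{F}(u)=\sum_aZ_a^2u+\chi^2Vu+G(x,\tau,u,Zu),$$
with $G$ smooth. All coefficients vanish outside the support of $\chi$, so
we may view $B$ as part of a torus and extend $f$ to it.

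\smallskip\noindent\emph{Step 2: existence and uniqueness.}
Let $(\cdot,\cdot)_k$ be the Sobolev product defined by the derivatives
$\partial^\mu$, $|\mu|\leq k$. The commutator $[\partial^\mu,Z_a]$ has order
at most $k$, and $Z_a+Z_a^*$ has order 0. Therefore
\begin{gather*}
(Z_a^2u,u)_k\leq-\|Z_au\|_k^2+C\|Z_au\|_k\|u\|_k,\\
(\chi^2Vu,u)_k\leq C\|u\|_k^2 .
\end{gather*}
The Moser estimate gives
$$\|G(x,\tau,u,Zu)\|_k\leq C(\|u\|_{C^1})\,(1+\|u\|_k+\|Zu\|_k).$$
Absorbing the terms in $\|Zu\|_k$, we obtain
$$(\mathcal{F}(u),u)_k\leq C_k(\|u\|_{C^1})\,(1+\|u\|_k^2).$$

We conclude by Galerkin's method (compare \cite[Chapter 15]{Tay11}). Let
$\Pi_\ell$ be the orthogonal projection onto trigonometric polynomials of
degree at most $\ell$. The solutions of the ordinary differential equations
$\partial_\tau u_\ell=\Pi_\ell\mathcal{F}(u_\ell)$, $u_\ell(0)=\Pi_\ell f$,
satisfy
$$\frac{d}{d\tau}\|u_\ell\|_k^2\leq2C_k(\|u_\ell\|_{C^1})(1+\|u_\ell\|_k^2).$$
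One value of $k$ large enough for the Sobolev embedding in $C^1$ gives a
$C^1$ bound on an interval $[0,\tau_0]$ independent of $\ell$. Gronwall's
lemma then bounds every Sobolev norm on this same interval, and the equation
bounds the derivatives in $\tau$. A subsequence converges to a smooth
solution $u$. The same estimate with $k=0$, applied to the difference of
two solutions, shows that $u$ is unique. This proves the uniqueness in the
theorem.

At $\tau=0$ we have $w_j=0$, because $f$ is CR. So the expression in
parentheses in \eqref{eq:heat} equals $df(V)+J\,df(S)$ at $\tau=0$, and this
vector points strictly into $\cY$. The support of $\chi$ is compact, so
after decreasing $\tau_0$ the map $u$ sends $B\times[0,\tau_0]$ into $\cY$.

\smallskip\noindent\emph{Step 3: the solution is holomorphic.}
We now have $d\Phi=u^*\gamma\wedge\Phi$. Evaluating on
$(\bar L_j,\bar L_k)$ shows that $\bar L_kw_j-\bar L_jw_k$ is a combination
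of the components of $w$ with smooth coefficients. Evaluating on
$(\bar L_0,\bar L_k)$ and using \eqref{eq:flow}, we get on $\{\chi>0\}$
$$\bar L_0w_k=\frac{\chi^2}{2n}\sum_j\bar L_kL_jw_j+O(|w|+\chi|Dw|).$$
By \eqref{eq:levi} and the first of these two relations,
$$\sum_j\bar L_kL_jw_j=\sum_jL_j\bar L_jw_k+2\ii\varepsilon_kSw_k+O(|w|+|Dw|).$$
Together with \eqref{eq:box}, this gives
\begin{equation}\label{eq:w}
\partial_\tau w_k=\chi^2Vw_k+\frac{\chi^2}{2n}
\big(\Delta w_k+2\ii\varepsilon_kSw_k\big)+O(|w|+\chi|Dw|).
\end{equation}

For each $j$ we have $S\equiv\pm[X_j,Y_j]$ modulo $D$. An integration by
parts gives, in $L^2$,
$$|(\chi^2Sv,v)|\leq\|\chi X_jv\|^2+\|\chi Y_jv\|^2+C\|v\|\,\|\chi Dv\| ,$$
and by summing over $j$,
$$(2n+2)\,|(\chi^2Sv,v)|\leq\|\chi Dv\|^2+C\|v\|\,\|\chi Dv\| .$$
We pair \eqref{eq:w} with $w_k$, integrate over $\{\chi>0\}$ and sum over
$k$. The factor $\chi^2$ prevents boundary terms, and we find
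\begin{align*}
\frac12\frac d{d\tau}\|w\|^2
&\leq-\frac1{2n}\Big(1-\frac1{n+1}\Big)\|\chi Dw\|^2
+C\|w\|\big(\|w\|+\|\chi Dw\|\big)\\
&\leq C'\|w\|^2 .
\end{align*}
Since $w=0$ at $\tau=0$, it vanishes identically. By \eqref{eq:flow}, also
$\Phi(\bar L_0)=0$. Thus $u\circ\iota^{-1}$ is a holomorphic extension of $f$
near $x_0$.
\end{proof}

\begin{cor}\label{cor:ext}
(a) A CR diffeomorphism between the boundaries of two fillings extends to a
unique germ of biholomorphism.

(b) If $\cX$ is a filling of the twistor space $\cT$ of a QC-manifold, then
near $\cT$ the map $\sigma$ extends to a free antiholomorphic involution,
and $\Theta$ extends to a holomorphic line subbundle of $\Lambda^{1,0}\cX$
with $\sigma^*\Theta=\overline\Theta$.
\end{cor}

\begin{proof}
Since $2n+1\neq1$, the signature of the Levi form determines the inward side.
So Theorem \ref{thm:ext} applies to a CR diffeomorphism and to its inverse,
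and the two extensions are inverse to each other by uniqueness. This proves
(a). Applying it to $\sigma:(\cX,J)\to(\cX,-J)$ extends $\sigma$, and
$\sigma^2=\mathrm{id}$ by uniqueness.

Let $\cY=\mathbb{P}(\Lambda^{1,0}\cX)$, a complex manifold with boundary.
Restriction identifies $\Lambda^{1,0}\cX|_\cT$ with the annihilator of
$T^{0,1}\cT$. So $\Theta$ defines a section $\cT\to\partial\cY$, which is a
CR map by \eqref{eq:char}. The inward condition holds, because the projection
$\cY\to\cX$ is holomorphic. The extension given by Theorem \ref{thm:ext}
projects to an extension of the identity, so it is again a section. Its
invariance under $\sigma$ follows from uniqueness.
\end{proof}

\section{Realization of QC structures}

We can now prove the theorems of the introduction.

\subsection{The convex side}
We use the following part of Catlin's extension theorem.

\begin{thm}[\cite{Cat94}]\label{thm:catlin}
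Consider a smooth cooriented CR manifold of hypersurface type whose Levi form
has at least three positive eigenvalues at each point. Every relatively
compact, smoothly bounded domain in it lies in the boundary of a smooth
integrable almost complex manifold, which induces the given CR structure and
the given sign of the Levi form.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Local existence.} Let $x\in M$. Since $2n+1\geq3$, Theorem
\ref{thm:catlin} gives a filling $\cX$ of the part of $\cT$ over a ball
around $x$. By Corollary \ref{cor:ext}, we may assume that $\sigma$ acts on
$\cX$. Attach a collar to $\cX/\sigma$, and extend $J$ to the resulting
double cover $\widetilde\cX$ so that $\sigma$ remains antiholomorphic. The
extension need not be integrable outside $\cX$.

By Lemmas \ref{lm:normal} and \ref{lm:curves}, a neighbourhood of $C_x$ in
$\widetilde\cX$ is fibred over a manifold $\widetilde N$. The nearby fibres
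of $\cT$ belong to this fibration. So $M$ becomes a hypersurface of
$\widetilde N$, and near $C_x$ the manifold $\cX$ is the preimage of one
closed side $N$ of $M$. By Lemma \ref{lm:curves}, $N$ is quaternionic with
twistor space $\cX$.

Let $z=I\in\cT$. The projection of $T^{0,1}_z\cT$ contains $H^{0,1}_I$, and
it consists of $(0,1)$-vectors for $I_z$. Hence $I_z$ preserves $H$ and
restricts to $I$. Thus $M$ is a QC boundary with distribution $H$, and it is
convex by Proposition \ref{prop:CR}.

\emph{Uniqueness.} Let $N$ and $N'$ satisfy (i) over an open subset of $M$.
By Proposition \ref{prop:CR}, their twistor spaces $\cZ$ and $\cZ'$ are
fillings of the same $\cT$. The identity of $\cT$ extends to a unique germ of
biholomorphism, which commutes with $\sigma$ by uniqueness. It sends the
fibres of $\cZ$ close to a boundary fibre $C_x$ to $\sigma$-invariant
holomorphic spheres close to $C_x$. By Lemma \ref{lm:curves}, applied to an
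extension of $\cZ'$, these spheres are fibres of $\cZ'$. So the
biholomorphism descends to a quaternionic isomorphism. Conversely, a
quaternionic isomorphism fixing $M$ lifts to a biholomorphism fixing $\cT$.
This proves (iv).

\emph{Gluing.} Cover $M$ by a locally finite family of open sets $U_a$ that
are convex boundaries of manifolds $N_a$. By (iv), the germs of $N_a$ and
$N_b$ are identified along $U_a\cap U_b$, and the cocycle condition holds.
A partition of unity gives inward vector fields on these germs that are
respected by the identifications. Their flows identify the germ of $N_a$ with
that of $U_a\times[0,\infty)$, and turn the identifications into the identity.
We obtain a germ of quaternionic structure along $M\times\{0\}$ in
$M\times[0,\infty)$. By paracompactness it is defined on a neighbourhood
$N$, which satisfies (i).

\emph{The metric.} By Corollary \ref{cor:ext}, after shrinking $N$, the
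bundle $\Theta$ extends to the twistor space of $N$. On the boundary fibres,
$\eta_+$ is a nowhere vanishing section of $\Theta\otimes\cO(2)$ that
annihilates vertical vectors. So $\Theta$ is admissible, and Proposition
\ref{prop:metric} applies, with $\rho>0$ in the interior. By convexity,
$h|_H=-2\nabla d\rho|_H$ is positive. Shrinking $N$ once more gives (ii) and
(iii).
\end{proof}

\subsection{The concave side}
We use here the classical theorem of Lewy \cite[Section 14.1]{Bog91}. On a
smooth hypersurface of a complex manifold whose Levi form has eigenvalues of
both signs, every smooth CR function extends holomorphically to a full
neighbourhood. The germ of the extension is unique, and the same holds for CR
maps into complex manifolds.

\begin{proof}[Proof of Theorem \ref{thm:two}]
The implication (a)$\Rightarrow$(b) is \cite[Theorem 1.1]{Duc06}, and
(b)$\Rightarrow$(c) is clear.

Assume (b), with ambient manifold $N$. By Proposition \ref{prop:CR}, $\cT$ is
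a hypersurface of the complex manifold $\cZ$. The proofs of Corollary
\ref{cor:ext} and of (iv) now work on both sides, with Lewy's theorem in place
of Theorem \ref{thm:ext}. So the germ of $N$ is unique, and $\Theta$ extends
to an admissible bundle near $\cT$. Proposition \ref{prop:metric} gives the
metrics.

As a family of real curves in a complex manifold, $N$ has an analytic atlas in
which $\cQ$ and $\cZ\to N$ are analytic. Let $x\mapsto v(x)$ be a local
analytic choice of a nonzero vertical $(1,0)$-vector over $x$, and let $\theta$
be a local holomorphic generator of $\Theta$. The function $\theta(v(x))$ is
analytic. By Lemma \ref{lm:form}, it is the product of $\rho$ and a
nonvanishing smooth function. So the real part of a constant multiple of it
is a local analytic defining function of $M$. Then
$H=TM\cap\bigcap_iI_i(TM)$ is analytic, which is (a).

Finally assume (c). Let $N_-$ be the concave manifold, let $N_+$ be given by
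Theorem \ref{thm:main}, and let $\cZ_\pm$ be their twistor spaces. Both have
CR boundary $\cT$. We glue them by a standard formal argument. Extend $\cZ_-$
across $\cT$ to an almost complex manifold $\widetilde\cZ$, whose Nijenhuis
tensor is then flat along $\cT$. In a collar of $\cZ_+$, write
$\partial_t=V+JS$ with $V,S$ tangent to the level sets of $t$. The equation
$$dF(\partial_t)=dF(V)+J\,dF(S),\qquad F|_\cT=\mathrm{id},$$
determines a formal series in $t$. By Borel's lemma, it is the Taylor series
of a smooth map $F$ into $\widetilde\cZ$.

Use the notation of Section 4, with $\chi=1$ and $\Phi=F^*\vartheta$. We have
$\Phi(\bar L_0)=O(t^\infty)$ and $d\Phi=F^*\gamma\wedge\Phi+O(t^\infty)$.
Hence $\bar L_0w_k$ is a combination of the components of $w$ with smooth
coefficients, up to $O(t^\infty)$. As $w=0$ on $\cT$, it follows by induction
that $w=O(t^\infty)$. So $F$ is holomorphic to infinite order along $\cT$, and
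is a diffeomorphism near $\cT$ onto its image. By the signatures of the Levi
forms, this image lies on the side opposite to $\cZ_-$.

Thus $F$ makes $\cZ_+\cup\cZ_-$ a smooth manifold with a smooth integrable
almost complex structure, that is, a complex manifold. By Lewy's theorem,
$\sigma$ extends antiholomorphically across $\cT$, and near $\cT$ the extension
agrees with the involutions of $\cZ_\pm$. By Lemma \ref{lm:curves}, the fibres
of $\cZ_\pm$ form a smooth fibration, and $N_+\cup N_-$ is a quaternionic
manifold. This is (b).
\end{proof}

\subsection{Examples}
We prove Theorem \ref{thm:ex} with a Hamiltonian deformation of the flat twistor
space, as in \cite{LeB91}, written in the Dolbeault form of \cite{MW09}. The
use of a flat function that is holomorphic on one side only comes from the
constructions of non-embeddable CR structures (\cite{JT83}, \cite{BH17}).

\smallskip\noindent\emph{The deformation.}
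Write $z=(\zeta,q,p)\in\C^2\times\C^{2n}\times\C^2$. Let $j$ act on each
factor $\C^2$ by $(z_0,z_1)\mapsto(-\bar z_1,\bar z_0)$. Put
$$\Omega=d\zeta_0\wedge dp_1-d\zeta_1\wedge dp_0-\sum_adq_{2a-1}\wedge dq_{2a},
\qquad\theta_0=\Omega(z,dz),$$
so that $\Omega(z,jz)=2\re\langle p,\zeta\rangle-|q|^2$. The real lines of
$\C P^{2n+3}$ near $C_0=\{q=p=0\}$ are the graphs $(q,p)=(y\zeta,b\zeta)$, with
$x=(y,b)\in\HH^n\times\HH$. The flat model is the domain
$\{2\re b\geq|y|^2\}$.

Let $f$ be a smooth function on $\C$ with $f(\bar s)=\overline{f(s)}$ and
$f(s)=\exp(-s^{-1/2})$ for $\re s\geq0$. It is flat at $0$. We set
$$s=\frac{\langle p,\zeta\rangle}{|\zeta|^2},\qquad
G=f(s)\,\frac{q_1^4+q_2^4}{|\zeta|^4},\qquad
\kappa=\zeta_0d\zeta_1-\zeta_1d\zeta_0,$$
and $\theta=\theta_0+G\bar\kappa$. Let $X_G$ be the $(1,0)$-field with
$\iota_{X_G}d\theta_0=\partial G$. Near $\{q=0\}$, define a new almost complex
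structure whose $(0,1)$-vectors are $v+\bar\kappa(v)X_G$, where $v$ is a
standard $(0,1)$-vector. The action of $\C^*$ is holomorphic for it. The map
$j$ is antiholomorphic, and $j^*\theta=\bar\theta$. We get an almost complex
structure $J$ near $C_0$ in $\C P^{2n+3}$, with an involution $\sigma$. The
difference between $J$ and the standard structure is $O(|q|^3)$, and is flat
along $C_0$.

With $\mu=\zeta_1/\zeta_0$, we have
$$G\bar\kappa=f\Big(\frac{p_0+p_1\bar\mu}{\zeta_0+\zeta_1\bar\mu}\Big)
\frac{q_1^4+q_2^4}{(\zeta_0+\zeta_1\bar\mu)^2}\,d\bar\mu .$$
So on $\{\re s\geq0\}$ this form is $\bar\partial$-closed, and
$d\theta=d\theta_0+\partial G\wedge\bar\kappa$. Since $\partial G(X_G)=0$, the
kernel of $d\theta$ is exactly the new $(0,1)$-distribution. Hence $J$ is
integrable on this set, and $d\theta$ is a holomorphic symplectic form on the
cone. Moreover $2\theta$ is the contraction of $d\theta$ with the Euler field.
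It therefore spans a holomorphic, $\sigma$-invariant line bundle $\Theta$ of
$(1,0)$-forms, of degree $-2$ on the curves close to $C_0$.

\smallskip\noindent\emph{The QC structure.}
By Lemma \ref{lm:curves}, the real $J$-curves $C_x$ near $C_0$ are graphs
$(q,p)=\Psi_x(\zeta)$ of sections of $\cO(1)^{2n+2}$. We parametrize them so
that the orthogonal projection of $\Psi_x$ onto the holomorphic sections is
$(y\zeta,b\zeta)$. The lines with $y=0$ are still holomorphic, so the
$q$-component of $\Psi_x$ is $O(|y|)$. In the equation for a graph,
$\bar\partial\Psi_x$ is a sum of terms containing a coefficient of $X_G$.
Inverting $\bar\partial$, we see that in every $C^k$ norm
$\Psi_x-(y\zeta,b\zeta)$ is $O(|y|^3)$ and is flat at $x=0$.

Let $r(x)$ be the real part of $\theta$ on the derivative with respect to
$\zeta_1$ of the map $\zeta\mapsto(\zeta,\Psi_x(\zeta))$, at $\zeta=(1,0)$. Then
$$r=2\re b-|y|^2+O(|y|^3),$$
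and on $C_x$ we have
$$\re s=\re b+O(|y|^3)=\tfrac12(r+|y|^2)+O(|y|^3).$$
So for small $x$ with $r(x)\geq0$, the curve $C_x$ lies in $\{\re s\geq0\}$. By
Lemma \ref{lm:curves}, a neighbourhood $N$ of $0$ in $\{r\geq0\}$ is a
quaternionic manifold with boundary, and $\Theta$ is admissible on its twistor
space. Both $\cQ$ and $r$ agree with those of the flat model to infinite order
at $0$.

The function $r$ is a smooth multiple of the function $\rho$ of Lemma
\ref{lm:form}, because it is computed on a vertical vector. We have $\rho(0)=0$,
since $\theta$ vanishes on the tangent spaces of $C_0$, and $dr(0)\neq0$. So the
factor is nonzero near $0$, and $\rho$ vanishes on $M=\{r=0\}$. By Proposition
\ref{prop:metric}, $d\eta_i|_H=h(I_i\cdot,\cdot)|_H$, and $h|_H$ is positive near
$0$ by comparison with the model. Thus $M$ is a convex QC boundary near $0$, and
in particular $H$ is integrable.

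\begin{proof}[Proof of Theorem \ref{thm:ex}]
Suppose that $H$ is analytic near $0$. By Theorem \ref{thm:two} and part (iv) of
Theorem \ref{thm:main}, $N$ extends across $M$ near $0$ as a quaternionic
manifold, which is analytic. Its Weyl tensor vanishes to infinite order at $0$,
hence identically near $0$. So for small $t>0$, the curve
$C=\{q=0,\ p=t\zeta\}$ has a simply connected neighbourhood $U$ that is
biholomorphic to a neighbourhood of a line in $\C P^{2n+3}$.

Let $\mathcal{L}$ be the line bundle on $U$ whose sections are the holomorphic
functions of degree 1 on the deformed cone. The volume form $(d\theta)^{n+2}$
shows that $\mathcal{L}^{2n+4}$ is the anticanonical bundle. Roots of line
bundles are unique on a simply connected manifold, so $\mathcal{L}$ corresponds
to $\cO(1)$. Linear forms then give a section $\psi$ of $\mathcal{L}$ vanishing
on $C$ with any prescribed holomorphic first-order part. We take this part to be
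$q_2$, which is possible because the deformation is $O(|q|^3)$.

The function $\psi$ satisfies $\bar\partial\psi+X_G(\psi)\bar\kappa=0$, with the
standard $\bar\partial$. In particular it is holomorphic in $(q,p)$ for fixed
$\zeta$, and we can expand it in powers of $q$ and $p-t\zeta$. The field $X_G$
raises the degree by at least 2, and
$X_G(q_2)=2f(t)|\zeta|^{-4}q_1^3$ up to terms of degree 4. So the coefficient
$\varphi(\zeta)$ of $q_1^3$ in $\psi$, which is homogeneous of degree $-2$,
satisfies
$$\bar\partial\varphi=-2f(t)\,|\zeta|^{-4}\bar\kappa .$$
Then $\varphi\kappa$ is a 1-form on $\C P^1$, and since $f(t)\neq0$ its
differential is a nonzero multiple of the area form. This contradicts Stokes'
theorem.
\end{proof}

\section{Final remarks}

The hypothesis $n\geq1$ is used in three places: in Lemma \ref{lm:hess}, which
needs $H\neq0$; in Catlin's theorem; and in the flow \eqref{eq:flow}, where $2n$
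is the trace of the Levi form. For conformal 3-manifolds, which correspond to
$n=0$, rigidity fails: LeBrun \cite{LeB85} showed that the second fundamental
form can be prescribed for analytic data.

Theorem \ref{thm:main} gives a metric near $M$ only. We do not know for which
compact $M$, beyond the deformations of the sphere treated in \cite{Biq02}, this
metric continues to a complete one.

\end{document}
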